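# Classification of Hamiltonian torus actions on conical symplectic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify conical symplectic varieties with a Hamiltonian action of a torus $T$ of any dimension, in terms of their reductions. Such a variety is determined by its generic reduction $Y$, a homomorphism from the character lattice of $T$ to $\operatorname{Cl}(Y)$, and a hyperplane arrangement. We determine exactly which triples occur. No symplectic resolution is assumed. When $Y$ is a point, this leads to a proof of the Arbo–Proudfoot conjecture over $\mathbb C$. When $Y$ is a surface, it gives a classification by Dynkin data. The first step is to prove that torus reductions of arbitrary affine symplectic varieties have symplectic singularities.

## 1. Introduction

We work over $\mathbb C$. A *symplectic variety* is a normal variety with a symplectic form $\omega$ on its smooth locus that extends to a regular 2-form on a resolution [Be]. It is *conical* if it is affine, its coordinate ring is positively graded (non-negatively graded, with $\mathbb C$ in degree 0), and $\omega$ is homogeneous of weight $\ell>0$. Every symplectic singularity is analytically conical [NO, XZ2, Od]. We do not use this fact, but it shows that the conical case is the general one.

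Throughout, $T$ is a torus of dimension $r\ge1$, with character lattice $M$, cocharacter lattice $N$ and Lie algebra $\mathfrak t$. A moment map is written $\mu$, with components $\mu_a$ for $a\in\mathfrak t$. The reduction $\mu^{-1}(0)/\!/T$ is written $X/\!/\!/T$.

### Previous results

Toric hyperkähler (hypertoric) varieties are the reductions of symplectic vector spaces by diagonalizable groups. They carry a Hamiltonian torus of half their dimension. Namikawa [N1] described their $\mathbb Q$-factorial terminalizations and Poisson deformations.

Arbo and Proudfoot [AP] conjectured that this symmetry characterizes them. More precisely, they conjectured that all conical symplectic varieties with such a torus, and their proper crepant partial resolutions, are classified by zonotopal tilings. Smooth analogues are due to Bielawski [Bi] and Losev [Lo].

The best result I know on the conjecture is Namikawa's. A conical symplectic variety with a half-dimensional Hamiltonian torus is toric hyperkähler, *provided it has a projective symplectic resolution*. The isomorphism is analytic in [N2], and algebraic for $\ell=2$ in [N3]. According to [N3], the latter theorem was also announced by Hubbard.

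For smaller tori I know of no comparable classification. Reductions of vector spaces by tori are known to have symplectic singularities [AP, N1]. Torus reductions of general conical symplectic singularities belong to the conjectural picture of Xu and Zhuang [XZ1, §3.1].

### New results

**Theorem A.** *Let $X$ be an affine symplectic variety of dimension $2n$ with an effective Hamiltonian action of $T$. Then $Q=X/\!/T$ has canonical singularities and trivial canonical class, and $\mu:Q\to\mathfrak t^*$ is flat. Every nonempty scheme-theoretic fibre, with its induced Poisson bracket, is a disjoint union of symplectic varieties of dimension $2n-2r$.*

A **$T$-cone** of weight $\ell>0$ is an affine symplectic variety $X=\operatorname{Spec}R$ with an effective Hamiltonian $T$-action and a commuting $\mathbb G_m$-action, such that $\omega$ and $\mu$ have weight $\ell$ and $R^T$ is positively graded. Every conical symplectic variety with a commuting effective Hamiltonian $T$-action is a $T$-cone, once $\mu$ is normalized to vanish at the vertex.

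To *twist* a $T$-cone is to multiply its $\mathbb G_m$-action by a cocharacter of $T$. Two $T$-cones are *equivalent* if, after a twist, there is a $T\times\mathbb G_m$-equivariant symplectic isomorphism between them.

Fix $\theta\in M_{\mathbb R}$ with $\langle a,\theta\rangle\neq0$ for all nonzero $a\in N$. A **datum** of weight $\ell$ is a triple $(Y,c,\mathbf a)$ of the following kind.

* $Y$ is a symplectic variety with a $\mathbb G_m$-action for which $\omega_Y$ has weight $\ell$. The variety $Y^{\rm aff}=\operatorname{Spec}\Gamma(Y,\mathcal O)$ is conical, and $Y\to Y^{\rm aff}$ is projective and birational. We allow $Y$ to be a point.
* $c:M\to\operatorname{Cl}(Y)$ is a homomorphism with $\mathbb Q$-Cartier values, and $c(\theta)$ is ample.
* $\mathbf a=\{a_1,\dots,a_m\}$ is a finite multiset of primitive vectors of $N$ with $\langle a_i,\theta\rangle>0$. Equivalently, it is a rational central multi-arrangement in $\mathfrak t^*$.

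Put $k_\pm=\max(\pm k,0)$.

**Theorem B.**

1. *Equivalence classes of $T$-cones of weight $\ell$ are in bijection with isomorphism classes of data of weight $\ell$. Under this bijection $Y$ is the GIT reduction of $X$ at $\theta$, and $Y^{\rm aff}=X/\!/\!/T$.*
2. *The pair $(Y,c)$ determines a Poisson algebra $S(Y,c)=\bigoplus_{\lambda\in M}S_\lambda$, constructed in §5. The $T$-cone with datum $(Y,c,\mathbf a)$ has coordinate ring*
$$R=\bigoplus_{\lambda\in M}S_\lambda\cdot\prod_{i=1}^m\mu_{a_i}^{\langle a_i,\lambda\rangle_-}.\tag{1}$$
3. *Some one-parameter subgroup of $T\times\mathbb G_m$ makes this variety conical if and only if*
$$\text{no nonzero }\lambda\in M\text{ satisfies }c(\lambda)=0\text{ and }\langle a_i,\lambda\rangle=0\text{ for all }i.\tag{2}$$

Following [AP], a *$T$-hypertoric variety* is a symplectic variety $W$ of dimension $2r$ with an effective Hamiltonian $T$-action and a commuting $\mathbb G_m$-action giving $\omega$ weight 2. One requires that $\Gamma(W,\mathcal O)$ be finitely generated and positively graded, and that $W\to W^{\rm aff}$ be proper and an isomorphism over the smooth locus. This map need not be projective.

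**Theorem C.**

1. *Every conical $T$-cone of dimension $2r$, of any weight, is isomorphic as a Hamiltonian $T$-variety to $\mathbb C^{2m}/\!/\!/K$. Here $K$ is the possibly disconnected kernel of the map $\mathbb G_m^m\to T$ given by primitive vectors $a_1,\dots,a_m$ spanning $N_{\mathbb Q}$.*
2. *The Arbo–Proudfoot conjecture holds over $\mathbb C$: every $T$-hypertoric variety is isomorphic, as a Poisson $T\times\mathbb G_m$-variety, to the variety attached in [AP] to a zonotopal tiling.*

The *rank* of a conical symplectic variety is the dimension of a maximal torus in its group of graded symplectic automorphisms. Such a torus is always Hamiltonian (§8).

**Theorem D.** *Let $X$ be a conical $T$-cone of dimension $2n$.*

1. *$T$ is a maximal torus if and only if $X/\!/\!/T$ has rank zero. Thus Theorem B reduces the classification of all conical symplectic varieties to those of rank zero and their projective crepant partial resolutions.*
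2. *Suppose $T$ is maximal and $r=n-1$. Then, for given $\ell$ and up to equivalence, $X$ is determined by:*
   * *a Dynkin diagram of type $D$ or $E$, with weight lattice $\Lambda$ and simple roots $\alpha_i$;*
   * *a set $J$ of vertices;*
   * *a homomorphism $c:M\to\Lambda/\langle\alpha_j:j\in J\rangle$ such that the representative of $c(\theta)$ orthogonal to all $\alpha_j$, $j\in J$, is positive on the other simple roots;*
   * *a multiset $\mathbf a$ as above, satisfying (2).*

   *These data are unique up to diagram automorphisms, and all such data occur for a suitable $\ell$.*

In particular, Theorems C and D list all four-dimensional conical symplectic varieties of positive rank. In §8 we find among them infinitely many isolated singularities of rank one with trivial local fundamental group.

The proof uses two earlier ideas. One is the Altmann–Hausen description of torus actions by divisors on a quotient [AH]. The other is Kaledin's twistor deformation [Ka2], an algebraic form of minimal coupling [GS]. We prove the versions that we need.

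## 2. Conventions and quoted results

Let $\xi_a$ be the vector field of $a\in\mathfrak t$. Moment maps are $T$-invariant. Signs are chosen so that $\iota_{\xi_a}\omega=d\mu_a$ and $\{\mu_a,f\}=\xi_af=\langle a,\lambda\rangle f$ for $f$ of weight $\lambda$. We fix dual bases of $N$ and $M$, and write $\xi_i,\mu_i$ and $e_i\in M$ accordingly. *Bihomogeneous* refers to $T\times\mathbb G_m$. An open set is *big* if its complement has codimension at least 2.

Besides standard facts on torus actions, we use the following.

**(F1)** Symplectic varieties have canonical singularities [Be]. Conversely, a klt variety with a symplectic form on a big smooth open set is a symplectic variety [N0, Theorem 6].

**(F2)** Reflexive differential forms pull back along arbitrary morphisms of klt varieties, functorially and compatibly with Kähler differentials [Ke]. In particular, a subvariety $Z$ of a symplectic variety carries a 2-form $\omega_Z$ on $Z_{\rm reg}$, even if $Z$ lies in the singular locus.

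**(F3)** Let $V$ be klt with $K_V\sim0$, and projective and birational over an affine variety.

* If $D$ is a nef $\mathbb Q$-Cartier Weil divisor, then $H^i(V,\mathcal O(D))=0$ for $i>0$ [KMM, 1-2-5, 1-2-6].
* If $D_1,\dots,D_k$ are $\mathbb Q$-Cartier Weil divisors, then $\bigoplus_{p\in\mathbb Z^k}H^0(V,\mathcal O(\sum p_iD_i))$ is finitely generated [BCHM, Corollary 1.1.9]. That result applies because every divisor is relatively big, so a small positive multiple of $\pm D_i$ is $\mathbb Q$-linearly equivalent to a klt boundary containing an ample part.

## 3. Proof of Theorem A

Let $X=\operatorname{Spec}R$ be as in Theorem A, with $R=\bigoplus R_\lambda$ and quotient map $\pi:X\to Q$. For an irreducible closed $T$-stable subset $Z$, let $\sigma(Z)\subset M_{\mathbb R}$ be the cone spanned by the weights of $\mathbb C[Z]$.

**Lemma 3.1.** *If $a\in N$ is non-negative on $\sigma(Z)$, then $\mu_a$ is constant on $Z$. Moreover $\operatorname{rank}\omega_Z\le\dim Z^a$, where $Z^a=\operatorname{Spec}\bigoplus_{\langle a,\lambda\rangle=0}\mathbb C[Z]_\lambda$ is the fixed locus of $a$ in $Z$.*

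*Proof.* The map $(t,z)\mapsto a(t)z$ extends to $g:\mathbb A^1\times Z_{\rm reg}\to X$. The action map $\mathbb G_m\times X\to X$ pulls $\omega$ back to $\omega+d\log t\wedge d\mu_a$. By (F2), $g^*\omega$ is regular and equals $\omega_Z+d\log t\wedge d\mu_a$ for $t\neq0$. Hence $d\mu_a=0$ on $Z$, and $g^*\omega=\omega_Z$. Restricting to $t=0$ shows that $\omega_Z$ is generically pulled back from $Z^a$. ∎

**Lemma 3.2.**

1. *$R_\lambda\ne0$ for all $\lambda$. Hence $\mathbb C(Q)=\mathbb C(X)^T$ and $\dim Q=2n-r$.*
2. *The set $X^\circ$ of smooth points with trivial stabilizer is big, and $\mu$ is smooth on it.*
3. *If $D$ is a $T$-stable prime divisor, then $\sigma(D)$ is $M_{\mathbb R}$ or a half-space, and $\pi(D)$ is a prime divisor of $Q$.*

*Proof.* (1) No $\mu_a$ with $a\neq0$ is constant, so $\sigma(X)=M_{\mathbb R}$ by Lemma 3.1. The weight monoid is therefore a group. It equals $M$ by effectiveness.

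(2) The complement of $X^\circ$ in $X_{\rm reg}$ is a finite union of fixed loci of nontrivial diagonalizable groups. These are proper symplectic submanifolds. On $X^\circ$ the $\xi_i$ are independent, hence so are the $d\mu_i$.

(3) If $\sigma(D)=M_{\mathbb R}$, then $\dim\pi(D)=2n-1-r$. Otherwise take a nonzero $a\in N$ in the dual cone. By Lemma 3.1, $\xi_a$ lies in the kernel of $\omega_D$, which is generically one-dimensional. Since $D$ meets $X^\circ$, the dual cone lies in the line $\mathbb Ra$. It is not the whole line, because $a$ acts nontrivially on $D$. So $\sigma(D)=\{a\geq0\}$.

Lemma 3.1 now gives $\dim D^a=2n-2$. As $\sigma(D^a)=a^\perp$, the variety $\pi(D)=D^a/\!/T$ has dimension $2n-2-(r-1)$. ∎

For a rational top form $\Omega$ and a divisorial valuation $v=k\operatorname{ord}_E$, put $A_\Omega(v)=k(1+\operatorname{ord}_E\Omega)$. If $\Omega$ generates the canonical sheaf of a normal variety, this is the log discrepancy.

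**Lemma 3.3.** *Let $V$ be a normal affine $T$-variety on which all weights occur, and let $\Omega$ be a nonzero invariant rational top form. Choose rational eigenfunctions $\chi^\lambda$, multiplicative in $\lambda$, and write*
$$\Omega=\bar\Omega\wedge d\log\chi^{e_1}\wedge\dots\wedge d\log\chi^{e_r},$$
*with $\bar\Omega$ a rational top form on $V/\!/T$. Let $v=\operatorname{ord}_E$ be a $T$-invariant divisorial valuation with centre on $V$. Then its restriction $w$ to $\mathbb C(V)^T$ is divisorial, $T$ acts on $E$ with finite kernel, and $A_\Omega(v)=A_{\bar\Omega}(w)$.*

*Every divisorial valuation with centre on $V/\!/T$ arises in this way, up to a positive multiple.*

*Proof.* Invariance gives, for some $\nu\in N$,
$$v\Big(\sum g_\lambda\chi^\lambda\Big)=\min_\lambda\big(w(g_\lambda)+\langle\nu,\lambda\rangle\big),\qquad g_\lambda\in\mathbb C(V)^T.\tag{3}$$
If $w$ were trivial, $\nu$ would be non-negative on all of $M$, and $v$ would be trivial. So $w$ is nontrivial. By Abhyankar's inequality it is divisorial, say $w=k\operatorname{ord}_F$.

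Let $x$ be a uniformizer at $F$, and let $u_1,\dots,u_s$ lift a transcendence basis of $\mathbb C(F)$. Write $\bar\Omega=g\,d\log x\wedge du_1\wedge\dots\wedge du_s$, so that $A_{\bar\Omega}(w)=w(g)$.

Choose a basis $y_0,\dots,y_r$ of the group of monomials $x^i\chi^\lambda$ with $v(y_0)=1$ and $v(y_j)=0$ for $j>0$. The weights of $y_1,\dots,y_r$ are independent, so $T$ acts on $E$ with finite kernel. By (3), the residues of the $u_i$ and of $y_1,\dots,y_r$ form a transcendence basis of $\mathbb C(E)$. Since $\Omega=\pm g\bigwedge_i du_i\wedge\bigwedge_{j\ge0} d\log y_j$, we get $A_\Omega(v)=v(g)$.

Conversely, let $F=\operatorname{div}x$ be a prime divisor on a normal affine variety $Q'$ birational over $V/\!/T$. The normalized main component of $V\times_{V/\!/T}Q'$ has quotient $Q'$. Take for $E$ a component of its divisor $\{x=0\}$ that dominates $F$. ∎

*Proof of Theorem A.* Apply Lemma 3.3 to $\Omega=\omega^n$. Each prime divisor $F\subset Q$ is dominated by a $T$-stable prime divisor of $X$. So $1=kA_{\bar\Omega}(\operatorname{ord}_F)$ for a positive integer $k$, and hence $A_{\bar\Omega}(\operatorname{ord}_F)=1$. Thus $\bar\Omega$ generates the canonical sheaf of $Q$. By Lemma 3.3 all log discrepancies over $Q$ are positive, so $Q$ is canonical.

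*The case $r=1$.* After shifting $\mu$, it suffices to treat $Q_0=\operatorname{div}\mu$. We claim that for every divisor $F$ over $Q$ with $\operatorname{ord}_F\mu>0$,
$$A_{\bar\Omega}(\operatorname{ord}_F)\ge\operatorname{ord}_F\mu,\quad\text{with equality only if }F\text{ is a divisor on }Q.\tag{4}$$

Take $E$ over $F$ as in Lemma 3.3, and put $k=\operatorname{ord}_E\mu$. At the generic point of $E$, the form $\omega$ is regular and $\xi=\xi_1$ does not vanish. Choose a regular 1-form $\alpha$ there with $\alpha(\xi)=1$. Then
$$\omega^n=\alpha\wedge\iota_\xi\omega^n=n\,\alpha\wedge d\mu\wedge\omega^{n-1}.$$
Hence $\operatorname{ord}_E\omega^n\ge k-1$, which gives the inequality in (4).

Equality forces $\omega^{n-1}$ to restrict nontrivially to $E$. By (F2), the centre $Z\subset X$ of $E$ then has $\operatorname{rank}\omega_Z\ge2n-2$. If $Z$ is a divisor, so is $\pi(Z)$, by Lemma 3.2. Otherwise $\dim Z=2n-2$ and $\omega_Z$ is generically nondegenerate. The action formula in the proof of Lemma 3.1 gives $\iota_\xi\omega_Z=d(\mu|_Z)=0$. So $Z$ is fixed pointwise and embeds in $Q$, and again $\pi(Z)$ is a divisor. Since $\pi(Z)$ is the centre of $F$, this proves (4).

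Thus $Q_0$ is reduced and $(Q,Q_0)$ is plt. By [KM, 5.50, 5.51], $Q_0$ is a disjoint union of normal klt varieties.

Let $\Pi$ be the Poisson bivector on $Q_{\rm reg}$. Generically $\omega=\omega'+d\log\chi^{e_1}\wedge d\mu$, with $\omega'$ a form on $Q$. Then $\bar\Omega=\pm n\,d\mu\wedge\omega'^{\,n-1}$, while $\Pi$ is tangent to the fibres of $\mu$ and inverse to $\omega'$ on them. So the contraction of $\bar\Omega$ with $\Pi^{n-1}$ is a nonzero constant multiple of $d\mu$. This identity extends to all of $Q_{\rm reg}$.

At a smooth point of $Q_0$, the variety $Q$ is smooth and $d\mu\neq0$. Hence the bracket of $Q_0$ is nondegenerate there. Now (F1) applies.

*The general case.* Write $T=\mathbb G_m\times T'$. A component $X_1$ of a fibre of $X/\!/\mathbb G_m\to\mathbb A^1$ is a symplectic variety with a Hamiltonian $T'$-action. It is the image of a prime divisor $D\subset X$ on which $\mu_1$ is constant.

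If a nonzero $b\in\operatorname{Lie}T'$ acted trivially on $X_1$, then $\mu_b$ would also be constant on $D$. This contradicts Lemma 3.2(2). So $T'$ acts on $X_1$ with finite kernel. Dividing by this kernel, the statement on fibres follows by induction. Finally, $Q$ is Cohen–Macaulay and the fibres have codimension $r$, so $\mu$ is flat. ∎

## 4. The datum of a $T$-cone

For an affine $T$-variety $V$, let $V^\theta$ be the union of the open sets $V_f$, where $f=f_1\cdots f_r$ is a product of eigenfunctions whose weights span a cone containing $\theta$. By the choice of $\theta$, these weights form a basis of $M_{\mathbb Q}$. In the graded case the $f_j$ may be taken bihomogeneous.

The set $V^\theta$ is the GIT semistable locus for every character in a small open cone about $\theta$. It has a geometric quotient, projective over $V/\!/T$. Projectivity gives the following principle.

**(†)** *If $\mathbb C[V]^T$ is positively graded and $\mu$ has positive degree, then every nonempty closed $T\times\mathbb G_m$-stable subset of $V^\theta$ meets $\mu^{-1}(0)$.*

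We write $I=(\mu_1,\dots,\mu_r)$.

**Lemma 4.1.** *Let $V$ be an affine Poisson variety with a Hamiltonian $T$-action. Suppose it has invertible eigenfunctions $f_1,\dots,f_r$ whose weights form a basis of $M_{\mathbb Q}$. Let $P$ be the scheme $\mu^{-1}(0)$.*

*Then the $I$-adic completion of $\mathbb C[V]$ is $T$-equivariantly isomorphic to $\mathbb C[P][[\mu_1,\dots,\mu_r]]$. In the graded case, with bihomogeneous $f_j$, the isomorphism preserves degrees. Near each point of $P$, the space $V$ is analytically isomorphic to $P\times\mathfrak t^*$, with stabilizers constant along the second factor.*

*Proof.* Suitable linear combinations $\partial_i$ of the $T$-invariant derivations $f_j^{-1}\{f_j,\cdot\}$ satisfy $\partial_i\mu_j=\delta_{ij}$. The map
$$g\longmapsto\big(\exp(\textstyle\sum t_i\partial_i)\,g\big)\big|_P$$
is a ring homomorphism to $\mathbb C[P][[t_1,\dots,t_r]]$ sending $\mu_i$ to $t_i$. On associated graded rings it is left inverse to the surjection $\mathbb C[P][t_1,\dots,t_r]\to\operatorname{gr}_I\mathbb C[V]$. So it is an isomorphism on completions.

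The time-one flows of the fields $\sum t_i\partial_i$ give the analytic statement. They commute with $T$, and so preserve stabilizers. ∎

Now let $X=\operatorname{Spec}R$ be a $T$-cone. By Theorem A, $X_0=X/\!/\!/T$ is a conical symplectic variety; it is connected because it is a cone. Put
$$\mathcal Y=X^\theta/T,\qquad P=X^\theta\cap\mu^{-1}(0),\qquad q:P\to Y=P/T.$$

The map $\mathcal Y\to Q$ is projective and birational. Hence $Y\to X_0$ is projective and surjective with connected fibres. By Theorem A applied to the sets $X_f$, the connected scheme $Y$ is a symplectic variety of the same dimension as $X_0$. So $Y\to X_0$ is birational and $Y^{\rm aff}=X_0$.

By Lemmas 4.1 and 3.2(2), $P$ is normal and $T$ acts freely on a big open subset of $P$. All fibres of $q$ have dimension $r$. So $q$ is a principal bundle over a big open subset of $Y$ whose preimage is big. By normality,
$$q_*\mathcal O_P=\bigoplus_{\lambda}L_\lambda,\qquad L_\lambda=\mathcal O_Y(D_\lambda),\tag{5}$$
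for Weil divisors $D_\lambda$ depending linearly on $\lambda$.

Define $c(\lambda)=[D_\lambda]$. The local units $f_j$ show that these classes are $\mathbb Q$-Cartier. By GIT they are ample for $\lambda$ in a cone about $\theta$.

Conversely, $(Y,c)$ determines $P$ up to twist. Indeed, the $D_{e_i}$ can be chosen $\mathbb G_m$-stable, and two such choices differ by divisors of homogeneous rational functions.

The next proposition defines $\mathbf a$.

**Proposition 4.2.** *Let $S=\Gamma(X^\theta,\mathcal O)$. There is a unique multiset $\mathbf a$ of primitive vectors, positive on $\theta$, for which $R\subset S$ is given by (1).*

*Proof.* Let $a\in N$ be primitive. The scheme $Q_a=\{\mu_a=0\}\subset Q$ is connected, and is flat with normal fibres over a hyperplane. So it is a reduced prime divisor.

By normality, $R$ consists of the elements of $S$ having no pole along the prime divisors $D\subset X\setminus X^\theta$. Such a $D$ is $T\times\mathbb G_m$-stable, and $\theta\notin\sigma(D)$. By Lemma 3.2, $\sigma(D)=\{a\le0\}$ for a primitive $a$ with $\langle a,\theta\rangle>0$. By Lemma 3.1 and homogeneity, $\mu_a$ vanishes on $D$. Thus $\pi(D)=Q_a$.

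Let $D_1=D,D_2,\dots$ be the components of $\{\mu_a=0\}\subset X$. By Lemma 3.2, these are exactly the $T$-stable prime divisors over $Q_a$, and $\mu_a$ has order one along each. Therefore
$$\operatorname{ord}_{D_j}(g\chi^\lambda)=\operatorname{ord}_{Q_a}(g)+\langle\nu_j,\lambda\rangle,\qquad g\in\mathbb C(Q),$$
with distinct $\nu_j\in N$.

Poles of $g\chi^\lambda$ along all other divisors can be cleared by an element of $R_0$ that does not vanish identically on $Q_a$. Hence $\lambda$ is a weight of $\mathbb C[D_j]$ exactly when $\langle\nu_j,\lambda\rangle=\min_k\langle\nu_k,\lambda\rangle$. The cones $\sigma(D_j)$ therefore cover $M_{\mathbb R}$ and have disjoint interiors.

By Lemma 3.2(3), there is exactly one further component $D_2$, and $\sigma(D_2)=\{a\geq0\}$. In particular $D_2$ meets $X^\theta$. Also $\nu_1-\nu_2=m_aa$ for an integer $m_a>0$. For $f\in S_\lambda$ we obtain
$$\operatorname{ord}_Df=\operatorname{ord}_{D_2}f+m_a\langle a,\lambda\rangle.$$
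On $X^\theta$ the divisor of $\mu_a$ is $D_2$. So $f$ is regular along $D$ exactly when it is divisible in $S$ by $\mu_a^{m_a\langle a,\lambda\rangle_-}$. Distinct unstable divisors give distinct vectors $a$. Taking each with multiplicity $m_a$ proves (1).

For uniqueness, choose $\lambda$ with $\langle a,\lambda\rangle=-1$. The multiplicity of $a$ is the length of $S_\lambda/R_\lambda$ at the generic point of $Q_a$. ∎

## 5. The algebra $S(Y,c)$

Let $(Y,c)$ be the first two entries of any datum. Choose $\mathbb G_m$-stable divisors $D_\lambda$ representing $c(\lambda)$, linear in $\lambda$, and define $q:P\to Y$ by (5).

Call a $\mathbb G_m$-stable affine open set $U\subset Y$ *small* if $B=\mathbb C[q^{-1}U]$ has bihomogeneous units $f_1,\dots,f_r$ whose weights form a basis of $M_{\mathbb Q}$. Small sets cover $Y$, by Sumihiro's theorem and the $\mathbb Q$-Cartier hypothesis. Their intersections are small. The map $(q,f_1,\dots,f_r):q^{-1}U\to U\times\mathbb G_m^r$ is finite, and étale over $U_{\rm reg}\times\mathbb G_m^r$. So the normal variety $P$ is klt, and $q^{-1}(Y_{\rm reg})$ is big in it.

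Introduce variables $\mu_i$ of bidegree $(0,\ell)$ and put
$$\hat B=\bigoplus_\lambda B_\lambda[[\mu_1,\dots,\mu_r]].$$
A series is called homogeneous if all its terms have the same degree.

An *admissible bracket* is a continuous Poisson bracket on $\hat B$, of bidegree $(0,-\ell)$, such that:

* $\{\mu_a,f\}=\langle a,\lambda\rangle f$ for $f\in\hat B_\lambda$;
* the induced bracket on $\hat B_0/I=\mathbb C[U]$ is that of $Y$.

A *gauge equivalence* is a bigraded $\mathbb C[[\mu]]$-algebra automorphism of $\hat B$, equal to the identity modulo $I$, that carries one admissible bracket to another. Both notions restrict to smaller small sets.

**Lemma 5.1.** *On a small set, admissible brackets exist and any two are gauge equivalent. The gauge equivalences from an admissible bracket to itself are exactly the maps $\exp\{h,\cdot\}$, with $h\in I^2\hat B_0$ homogeneous of degree $\ell$. The element $h$ is unique.*

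*Proof.* Put $P'=q^{-1}(U_{\rm reg})$, and work on the completion of $P'\times\mathfrak t^*$ along $P'\times0$. Its functions of weight $\lambda$ are $\hat B_\lambda$, since $L_\lambda$ is reflexive. Thus invariant vector fields and bivectors on this smooth formal scheme act on $\hat B$.

An admissible bracket is nondegenerate along $P'$. To see this, filter the cotangent space by
$$\langle d\mu_1,\dots,d\mu_r\rangle\ \subset\ \langle\xi_1,\dots,\xi_r\rangle^\perp.$$
The first subspace is orthogonal to the second, and pairs perfectly with the quotient by the second. On the middle quotient the pairing is that of $Y$.

By the same linear algebra, admissible brackets correspond to closed $T$-invariant 2-forms $\Omega$ of degree $\ell$ with
$$\iota_{\xi_a}\Omega=d\mu_a,\qquad\Omega|_{P'}=q^*\omega_Y.\tag{6}$$
Modulo $I$, the top power of such a form does not depend on $\Omega$.

*Existence.* Choose linear combinations $\gamma_i$ of the $d\log f_j$ with $\gamma_i(\xi_j)=\delta_{ij}$. Take $\Omega=q^*\omega_Y+\sum\gamma_i\wedge d\mu_i$.

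*Equivalence.* We use Moser's argument. Let $\Omega_0,\Omega_1$ be two such forms, let $\epsilon=\sum\mu_i\,\partial/\partial\mu_i$, and let $\mathcal L_\epsilon$ be the Lie derivative. Put
$$\beta=\mathcal L_\epsilon^{-1}\iota_\epsilon(\Omega_1-\Omega_0).$$
Since $\Omega_1-\Omega_0$ restricts to zero on $P'$, we have $d\beta=\Omega_1-\Omega_0$. The form $\beta$ is $T$-invariant of degree $\ell$, has coefficients in $I$, and satisfies $\beta(\xi_a)=0$.

Each $\Omega_s=\Omega_0+s\,d\beta$ satisfies (6). Define $v_s$ by $\iota_{v_s}\Omega_s=-\beta$. This vector field has bidegree zero, kills the $\mu_i$, and vanishes modulo $I$. Modulo each $I^k$ it is polynomial in $s$, by the remark on top powers. Its flow therefore exists $I$-adically, and at $s=1$ it is a gauge equivalence.

*Automorphisms.* If $\varphi$ is a gauge equivalence preserving $\Omega$, then $\delta=\log\varphi$ is a symplectic vector field vanishing modulo $I$. So $\iota_\delta\Omega=dh$, where $h=\mathcal L_\epsilon^{-1}\iota_\epsilon\iota_\delta\Omega$ lies in $I^2\hat B_0$ and has degree $\ell$. It is unique because it is determined by $dh$. Conversely, for such an $h$, the derivation $\{h,\cdot\}$ kills the $\mu_i$ and maps $\hat B$ into $I\hat B$. So it exponentiates. ∎

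A *thickening* of $(Y,c)$ is a sheaf of Poisson algebras $\bigoplus\hat L_\lambda$ on $Y$ obtained by gluing admissible brackets on small sets along gauge equivalences.

**Proposition 5.2.** *A thickening exists and is unique up to isomorphism.*

*Proof.* For $k\ge2$ let $G_k$ be the group of the maps $\exp\{h,\cdot\}$ in Lemma 5.1 with $h\in I^k\hat B_0$. The $\mu_i$ are central in $\hat B_0$, so $\{I^j\hat B_0,I^k\hat B_0\}\subset I^{j+k}\hat B_0$. By the Baker–Campbell–Hausdorff formula, $G_k/G_{k+1}$ is central in $G_2/G_{k+1}$. Taking the leading term of $h$ identifies it with the additive group
$$(\mathbb C[U]\otimes\operatorname{Sym}^k\mathfrak t)_\ell.$$
Conjugation by any gauge equivalence respects this identification.

Take a finite cover by small sets $U_i$. By (F3), $H^1(Y,\mathcal O)=H^2(Y,\mathcal O)=0$. So the Čech complex with the above coefficients is exact in degrees 1 and 2.

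Choose admissible brackets on the $U_i$, and gauge equivalences $\varphi_{ij}=\varphi_{ji}^{-1}$ on overlaps. The composites $\varphi_{ij}\varphi_{jl}\varphi_{li}$ lie in $G_2$. If they all lie in $G_k$, their leading terms form a 2-cocycle. It is a coboundary, so correcting the $\varphi_{ij}$ by elements of $G_k$ moves the composites into $G_{k+1}$. The corrections converge $I$-adically. This proves existence.

Given two thickenings, pass to a common cover and choose gauge equivalences between them on each $U_i$. If these agree on overlaps modulo $G_k$, the leading terms of their differences form a 1-cocycle. Correcting in the same way gives an isomorphism in the limit. ∎

Define $S_\lambda$ to be the span of the homogeneous global sections of $\hat L_\lambda$, and put $S(Y,c)=\bigoplus S_\lambda$.

The $I$-adic leading term of a section lies in $H^0(Y,L_\lambda)\otimes\operatorname{Sym}^k\mathfrak t$ for some $k$. Multiplying leading terms shows that $S(Y,c)$ is a domain. Also $H^0(Y,L_\lambda)$ is a finite graded $\mathbb C[Y^{\rm aff}]$-module, so its degrees are bounded below. Hence $k$ is bounded in each fixed bidegree, and the bihomogeneous pieces of $S(Y,c)$ are finite-dimensional.

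**Lemma 5.3.** *If $H^1(Y,L_\lambda)=0$, then $S_\lambda$ is free over $\mathbb C[\mathfrak t^*]$ and $S_\lambda/IS_\lambda=H^0(Y,L_\lambda)$.*

*Proof.* The obstructions to lifting a section order by order lie in $H^1(Y,L_\lambda)\otimes\operatorname{Sym}^k\mathfrak t$. So a homogeneous basis of $H^0(Y,L_\lambda)$ lifts to $S_\lambda$. Leading terms show that the lifts are independent over $\mathbb C[\mathfrak t^*]$. They generate because repeated subtraction of leading terms terminates in each degree. ∎

## 6. Proof of Theorem B

### Uniqueness

Let $X$ have datum $(Y,c,\mathbf a)$. Twist it so that the grading on $P$ is the one chosen in §5. Let $\mathcal F_\lambda$ be the coherent sheaf on $\mathcal Y=X^\theta/T$ of functions of weight $\lambda$. By Lemma 4.1, the $I$-adic completions of the $\mathcal F_\lambda$ form a thickening of $(Y,c)$.

By the theorem on formal functions, $H^0(Y,\hat L_\lambda)$ is the $I$-adic completion of $H^0(\mathcal Y,\mathcal F_\lambda)$. The latter is a finite graded $R_0$-module and $I$ has positive degree. So completion does not change its homogeneous pieces. Thus
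$$\Gamma(X^\theta,\mathcal O)\cong S(Y,c)$$
as bigraded Poisson algebras over $\mathbb C[\mathfrak t^*]$. With Proposition 4.2, this proves part 2 and shows that the datum determines $X$ up to equivalence.

### Existence when $\mathbf a$ is empty

*Step 1: algebraization.* Choose a rational polyhedral cone $\sigma$ containing $\theta$, such that $c(\lambda)$ is ample for all nonzero $\lambda\in\sigma\cap M$. Put $S'=\bigoplus_{\lambda\in\sigma}S_\lambda$. By (F3) and Lemma 5.3,
$$S'/IS'=\bigoplus_{\lambda\in\sigma}H^0(Y,L_\lambda),$$
and this ring is finitely generated. By graded Nakayama, applied in each weight, $S'$ is a finitely generated Poisson domain. Also $S_0$ is positively graded.

Let $V=(\operatorname{Spec}S')^\theta$. Its scheme-theoretic zero fibre is $P$. Indeed, let $f$ be a section whose weight is interior to $\sigma$. By ampleness its nonvanishing locus $P_f$ is affine, with coordinate ring $(S'/IS')_f$. Such sets cover $P$, even if only weights in a small cone about $\theta$ are used.

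*Step 2: $V$ is a symplectic variety.* By Lemma 4.1, $V$ is locally $P\times\mathfrak t^*$ along $P$. So $V$ is normal along $P$, and hence everywhere by (†).

The linear algebra in Lemma 5.1 shows that the bracket is nondegenerate along $q^{-1}(Y_{\rm reg})$. Suppose that it degenerates somewhere on $V_{\rm reg}$. The closure of the degeneracy locus is a stable divisor. By (†) it meets $P$. Since $P$ is cut out by $r$ equations, the intersection has codimension at most one in $P$. It therefore meets the big open set $q^{-1}(Y_{\rm reg})$, a contradiction.

So $V_{\rm reg}$ is symplectic. The non-klt locus is closed and stable, and misses $P$ because $P$ is klt. It is empty by (†). By (F1), $V$ is a symplectic variety. The action of $T$ is effective, as it is effective on $P$.

*Step 3: affinization.* Apply Theorem A to the affine charts of $\mathcal Y=V/T$. It shows that $\mathcal Y$ is canonical, with canonical sheaf generated by the form $\bar\Omega$ of Lemma 3.3.

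The projective map $\mathcal Y\to\operatorname{Spec}S_0$ has a one-point fibre over a general point of $Y^{\rm aff}$. So it is generically finite. Hence $\mathcal Y$ is projective and birational over $Q=\operatorname{Spec}\Gamma(\mathcal Y,\mathcal O)$. The ring $\mathbb C[Q]$ is a graded domain finite over $S_0$, so it is positively graded.

As in (5), $V$ is the relative spectrum over $\mathcal Y$ of an algebra of $\mathbb Q$-Cartier divisorial sheaves. By (F3), $R=\Gamma(V,\mathcal O)$ is finitely generated. All weights occur in $R$, because $\mathcal Y\to Q$ is birational. Since $V$ is normal and quasi-affine, it is a big open subset of $X=\operatorname{Spec}R$. So the top power $\Omega$ of the symplectic form generates the canonical sheaf of $X$.

Let $v$ be an invariant divisorial valuation with centre on $X$. Its restriction $w$ has a centre on $Q$, and hence on $\mathcal Y$. Lemma 3.3 gives $A_\Omega(v)=A_{\bar\Omega}(w)>0$. Applying this on an equivariant resolution shows that $X$ is canonical. By (F1), $X$ is a $T$-cone.

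The affine sets $V_f$ covering $V$ equal the sets $X_f$, so $V\subset X^\theta$. Then $\mathcal Y$ is open in $X^\theta/T$ and proper over $Q$. Hence $V=X^\theta$, and $X$ has datum $(Y,c,\emptyset)$. By the uniqueness part, $X=\operatorname{Spec}S(Y,c)$.

### Existence in general

Write $S=S(Y,c)$. Let the $i$-th factor of $\mathbb G_m^m$ act on $\operatorname{Spec}S$ through $a_i$, and on coordinates $z_i,w_i$ of $\mathbb C^{2m}$ with weights $-1,1$. Choose the sign of the symplectic form on $\mathbb C^{2m}$ so that the moment map is $(\mu_{a_i}-z_iw_i)_i$. Put
$$X=(\operatorname{Spec}S\times\mathbb C^{2m})/\!/\!/\mathbb G_m^m.\tag{7}$$

Its coordinate ring is
$$\bigoplus_\lambda S_\lambda\prod_iz_i^{\langle a_i,\lambda\rangle_+}w_i^{\langle a_i,\lambda\rangle_-},$$
with the relations $z_iw_i=\mu_{a_i}$. The substitution $z_i\mapsto1$, $w_i\mapsto\mu_{a_i}$ identifies it with the domain (1). This identification is Poisson, because the reduction of the open set $\{\prod z_i\neq0\}$ is $\operatorname{Spec}S$.

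By Theorem A, $X$ is a symplectic variety. We have $R_\lambda=S_\lambda$ for $\lambda=0$ and for $\lambda$ in a cone about $\theta$. So $X$ is a $T$-cone with the same semistable locus as $\operatorname{Spec}S$. By Proposition 4.2 its datum is $(Y,c,\mathbf a)$. This proves part 1.

### The conical criterion

The bidegrees of $R$ span a rational polyhedral cone, and the piece of bidegree $(0,0)$ is $\mathbb C$. So some cocharacter of $T\times\mathbb G_m$ grades $R$ positively exactly when this cone contains no line. Equivalently, $R$ has no nonconstant bihomogeneous unit. For such a cocharacter, $\omega$ has positive weight because $\mu$ does.

Units of weight zero are constant. By (1),
$$R_\lambda R_{-\lambda}=S_\lambda S_{-\lambda}\prod_i\mu_{a_i}^{|\langle a_i,\lambda\rangle|}.$$
So $R_\lambda$ contains a unit exactly when all $\langle a_i,\lambda\rangle$ vanish and $S_\lambda$ contains a unit.

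A unit in $S_\lambda$ trivializes $L_\lambda$, so $c(\lambda)=0$. Conversely, if $c(\lambda)=0$, mutually inverse homogeneous generators of $L_{\pm\lambda}$ lift to $S_{\pm\lambda}$ by Lemma 5.3. The product of the lifts has bidegree $(0,0)$, so it equals 1. This proves part 3. ∎

## 7. Proof of Theorem C

### The affine case

If $\dim X=2r$, then $Y$ is a point. So $P=T$ and $S(Y,c)=\mathbb C[T^*T]$. Theorem B gives
$$R=\bigoplus_\lambda\mathbb C[\mathfrak t^*]\,\rho_\lambda,\qquad\rho_\lambda=\chi^\lambda\prod_i\mu_{a_i}^{\langle a_i,\lambda\rangle_-}.\tag{8}$$
If $X$ is conical, the $a_i$ span $N_{\mathbb Q}$ by (2). Then $T=\mathbb G_m^m/K$, and (7) becomes
$$X=\big(T^*(\mathbb G_m^m/K)\times\mathbb C^{2m}\big)/\!/\!/\mathbb G_m^m=\mathbb C^{2m}/\!/\!/K.$$
This proves part 1. When the $a_i$ generate $N$, this is the variety $Y(A,0)$ of [N1] whose matrix $B$ has rows $a_i$.

### Tilings

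Now let $\ell=2$. An *integral zonotope* is a set $F=\eta+\sum_i[-1,1]a_i\subset N_{\mathbb R}$, with $\eta\in N$ and primitive $a_i\in N$. We may take all $a_i$ positive on $\theta$. Let $\mathfrak M(F)$ be the spectrum of (8), graded by $\deg\mu_a=2$ and
$$\deg\rho_\lambda=\sum_i|\langle a_i,\lambda\rangle|-\langle\eta,\lambda\rangle=-\min_{x\in F}\langle x,\lambda\rangle.\tag{9}$$
This is the variety called $Y(F)$ in [AP, §3]. Translating $F$ twists the grading. So by Theorem B, every $T$-cone of dimension $2r$ and weight 2 is equivariantly isomorphic to some $\mathfrak M(F)$.

A *tiling* of an integral zonotope $Z$ is a polyhedral complex $\mathcal T$ of integral zonotopes with union $Z$. When $0$ is interior to $Z$, Arbo and Proudfoot construct a $T$-hypertoric variety $\mathfrak M(\mathcal T)$ covered by open subsets $\mathfrak M(F)$, $F\in\mathcal T$.

Let $W$ be any $T$-hypertoric variety. Then $W^{\rm aff}$ is a conical $T$-cone, so $W^{\rm aff}\cong\mathfrak M(Z)$ for some $Z$. By (9), $0$ is interior to $Z$.

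*Step 1: charts.* Call a $T\times\mathbb G_m$-stable affine open set $U\subset W$ a *chart* if it meets $\mu^{-1}(0)$. By properness, every nonempty closed stable subset of $W$ meets $\mu^{-1}(0)$. So Sumihiro's theorem shows that finitely many charts cover $W$.

For a chart $U$, the map $U/\!/T\to\mathfrak t^*$ is étale by Theorem A. It is birational, because $\mathbb C(W)^T=\mathbb C(\mathfrak t^*)$. So it is an open embedding. Its image is $\mathbb G_m$-stable and contains 0, and hence is all of $\mathfrak t^*$. Thus $U$ is a $T$-cone, and $U\cong\mathfrak M(F_U)$ for an integral zonotope $F_U$.

The only $T\times\mathbb G_m$-invariant functions on $U$ are constants. So $U$ has a unique closed $T\times\mathbb G_m$-orbit $O_U$, and $O_U\subset\mu^{-1}(0)$. Every stable open subset of $W$ containing $O_U$ contains $U$.

*Step 2: valuations.* For $x\in N_{\mathbb R}$, define a valuation $v_x$ of $\mathbb C(W)$ as follows. It takes the value $d+\langle x,\lambda\rangle$ on nonzero functions of bidegree $(\lambda,d)$. On a sum of functions of distinct bidegrees it takes the minimum value. By (8) and (9),
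$$F_U=\{x\in N_{\mathbb R}: v_x\text{ has a centre on }U\}.\tag{10}$$
The same holds for $W^{\rm aff}$ and $Z$. The valuative criterion of properness therefore gives $Z=\bigcup_UF_U$.

If $x\in F_U\cap F_{U'}$, then the centre of $v_x$ on $W$ lies in $U\cap U'\cap\mu^{-1}(0)$. In that case $U\cap U'$ is a chart, and $F_{U\cap U'}=F_U\cap F_{U'}$.

*Step 3: faces.* Let $U'\subset U$ be charts. The ideal of $U\setminus U'$ contains a bihomogeneous function $p(\mu)\rho_\lambda$ that does not vanish on $O_{U'}$. Since $\mu=0$ on this orbit, the homogeneous polynomial $p$ is constant. Hence $U'=U_{\rho_\lambda}$.

By (9) and (10), $F_{U'}$ is the face of $F_U$ on which $\lambda$ is minimal. Every face arises from such a localization. If $F_{U'}=F_U$, then $\lambda$ is constant on $F_U$. In that case $\rho_\lambda$ is a unit and $U'=U$.

Every chart lies in a member of our finite cover, by Step 1, so there are finitely many charts. Together with Step 2, this shows that the $F_U$ form a tiling $\mathcal T$ of $Z$. It also shows that $U\mapsto F_U$ is an isomorphism of posets.

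*Step 4: the tiling determines $W$.* The variety $W'=\mathfrak M(\mathcal T)$ has the same tiling. For each $F\in\mathcal T$, choose an equivariant Poisson isomorphism $\varphi_F$ between the corresponding charts of $W$ and $W'$.

An equivariant Poisson automorphism of $\mathfrak M(F)$ fixes $\mu$. It multiplies each $\rho_\lambda$ by a scalar, and these scalars are multiplicative in $\lambda$. So it is given by an element of $T$.

Thus for $F'\subset F$, the restriction of $\varphi_F$ differs from $\varphi_{F'}$ by an element $t_{F,F'}\in T$. These elements form a 1-cocycle on the order complex of $\mathcal T$. That complex is a triangulation of the convex set $Z$, so the cocycle is a coboundary.

After adjusting the $\varphi_F$ by elements of $T$, they all define the same birational map $W\dashrightarrow W'$. This map and its inverse are regular on every chart. It is therefore an isomorphism. ∎

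## 8. Proof of Theorem D, and examples

Let a torus act on a conical symplectic variety by graded symplectic automorphisms, and let $\mathrm{Eu}$ be the Euler field. Cartan's formula shows that $\mu_a=\ell^{-1}\omega(\xi_a,\mathrm{Eu})$ is a moment map.

*Proof of part 1.* Suppose that $T$ lies in a larger torus $\tilde T$. By Theorem A, $X/\!/\!/\tilde T$ has smaller dimension than $X_0=X/\!/\!/T$. Since it is the reduction of $X_0$ by $\tilde T/T$, this quotient torus acts nontrivially on $X_0$. So $X_0$ has positive rank.

Conversely, suppose that $T'=\mathbb G_m$ acts nontrivially on $X_0$ by graded symplectic automorphisms. We first lift the action to $Y$.

The exceptional divisors of $Y\to X_0$ have discrepancy zero. There are only finitely many such exceptional valuations over $X_0$ [KM, 2.36], so $T'$ fixes each of them. Choose an ample divisor $H$ on $Y$. After a linear equivalence, its push-forward to $X_0$ is $T'\times\mathbb G_m$-stable. Then $T'\times\mathbb G_m$ acts on $\bigoplus_kH^0(Y,kH)$, and hence on $Y$.

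Now carry out §5 with the grading by characters of $T'\times\mathbb G_m$, giving the $\mu_i$ weight zero for $T'$. The divisors, small sets and units can all be chosen equivariantly. The formulas of Lemma 5.1 are equivariant, and the Čech argument takes place in one weight space. So the thickening acquires an action of $T'$ that preserves the bracket and fixes $\mu$.

Each bihomogeneous piece of $S(Y,c)$ embeds in the sections modulo some $I^k$. So $T'$ acts algebraically on $S(Y,c)$, and it preserves the subring (1). This action commutes with $T\times\mathbb G_m$ and induces the given action on $X_0$. Hence $T$ is not maximal. ∎

*Proof of part 2.* Here $X_0$ is a conical symplectic surface, so $X_0=\mathbb C^2/\Gamma$ with $\Gamma\subset SL_2$ finite. We use the following classical facts.

* $X_0$ has rank zero exactly when $\Gamma$ is nonabelian, that is, of type $D$ or $E$. In that case the grading is determined by $\ell$, and the symplectic form is unique up to graded automorphisms.
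* The graded symplectic automorphism group is then $N_{SL_2}(\Gamma)/\Gamma$, which is the group of diagram automorphisms.
* The possible $Y$ are obtained from the minimal resolution by contracting a set $J$ of exceptional curves. They are $\mathbb Q$-factorial.
* Taking degrees on exceptional curves identifies the Picard group of the minimal resolution with $\Lambda$. The $j$-th curve has class $-\alpha_j$.

Thus $\operatorname{Cl}(Y)=\Lambda/\langle\alpha_j:j\in J\rangle$. The pull-back of a real class to the minimal resolution is its representative orthogonal to these $\alpha_j$. So ampleness is the stated positivity condition. Theorem B and part 1 complete the proof. ∎

Beauville [Be] asked for isolated symplectic singularities with trivial local fundamental group other than closures of minimal nilpotent orbits. The first examples were found in [BBFJLS], and Namikawa found toric hyperkähler ones. The classification gives the following supply.

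**Corollary E.** *Let $\varpi$ be a primitive, strictly dominant weight of type $D$ or $E$. Take $T=\mathbb G_m$, $\theta=1$, $J=\emptyset$, $c(1)=\varpi$ and $\mathbf a=\emptyset$. The resulting conical symplectic fourfold $X$ has rank one, an isolated singularity, and simply connected smooth locus. These fourfolds form infinitely many isomorphism classes of conical symplectic varieties.*

*Proof.* Here $Y$ is the minimal resolution and $P\to Y$ is a principal bundle. By Lemma 4.1 and (†), the big open set $X^\theta$ is smooth and $T$ acts freely on it.

The components of $\operatorname{Sing}X$ are even-dimensional Poisson subvarieties [Ka1]. Suppose that one of them, $Z$, is a surface. It misses $X^\theta$, so $\sigma(Z)\subset\mathbb R_{\le0}$. By Lemma 3.1 and homogeneity, $\mu|_Z=0$. Since the ideal of $Z$ is Poisson, $T$ acts trivially on $Z$. Hence $\pi(Z)=X_0$, and $R_kR_{-k}$ vanishes on $X_0$ for all $k>0$.

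It follows that no component $D$ of $\mu^{-1}(0)$ has $\sigma(D)=\mathbb R$. These cones cover $\mathbb R$, as in the proof of Proposition 4.2. So some $D$ has $\sigma(D)=\mathbb R_{\le0}$ and is unstable. This contradicts $\mathbf a=\emptyset$.

Thus only the vertex can be singular. The rank is one by Theorem D. The vertex is singular, because by the equivariant Darboux theorem a smooth conical symplectic fourfold has rank two.

The variety $\mathcal Y$ is proper over the cone $Q$. So it is homotopy equivalent to its fibre over the vertex, a tree of rational curves $C_i$. The homotopy sequence of the $\mathbb G_m$-bundle $X^\theta\to\mathcal Y$ gives
$$\pi_1(X_{\rm reg})=\pi_1(X^\theta)=\mathbb Z/\gcd_i(\varpi\cdot C_i)=0.$$

Finally, maximal tori are conjugate and $\mathbb G_m$ has only two automorphisms. By Theorem D, each isomorphism class therefore arises from only finitely many $\varpi$. ∎
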